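# Index Theorems and Spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvalues at the fixed points of an endomorphism of projective space satisfy, in general, more relations than the classical index theorems provide. The same happens at the singular points of polynomial vector fields. We prove that, in all dimensions and all degrees at least two, none of these further relations is an index theorem. Every identity that expresses a constant as a sum of local holomorphic functions of the eigenvalues is a combination of the formulas of Lefschetz–Guillot, Euler–Jacobi, Camacho–Sad and Baum–Bott. We also obtain a converse to the Baum–Bott theorem on any projective manifold, for sufficiently positive twists.

## §0. Introduction

Let $f$ be an endomorphism of $\mathbf P^n$ with simple fixed points $p_1,\dots,p_N$. Let $\chi(p_i)\in\mathbf C^n$ be the vector of elementary symmetric functions of the eigenvalues of $I-Df(p_i)$. By an *index theorem* we mean an identity
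$$R_1(\chi(p_1))+\cdots+R_N(\chi(p_N))\;=\;\text{constant},\tag{0.1}$$
valid for all maps of the same degree near $f$. The $R_i$ are germs of holomorphic functions. They need not be algebraic, and they need not be equal to one another. The same definition applies to singular points of vector fields and foliations.

The holomorphic Lefschetz formula is an identity of this kind, and so are its refinements by Ueda [U], Guillot [G] and Abate [A]. Guillot observed that these cannot account for all relations among the eigenvalues; see [G] and [GR, Problem 1.1]. Ramírez [R] proposed to look for the missing relations among new index theorems, to be derived from the Woods Hole formula.

Whether new index theorems exist has been decided in three cases.

- For $n=1$ there is only one relation, as Fatou already knew (see [GR]).
- For foliations of $\mathbf P^2$, Lins Neto and Pereira [LP] showed that the Baum–Bott formula is the only relation among the Baum–Bott indices.
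- For quadratic vector fields on $\mathbf C^2$, Kudryashov and Ramírez [KR] found the missing relation by computer. From its explicit form they deduced that no new identity equates a rational function of the finite spectra with a symmetric rational function of the indices at infinity. Their functions need not be sums of local terms.

We settle the question in general. There are no new index theorems for endomorphisms of $\mathbf P^n$ (Theorem 3.1), for foliations by curves (Corollary 3.2), or for polynomial vector fields on $\mathbf C^n$ (Theorem 4.1). All three results come from a theorem on denominators (Theorem 2.4): a local index is an entire function divided by the Jacobian determinant. We do not describe the relations that are not of the form (0.1), and that part of Guillot's problem remains open.

Quadratic maps of $\mathbf P^2$ show what is involved. There are seven fixed points. The traces $t_i$ and determinants $\delta_i$ of $I-Df(p_i)$ satisfy
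$$\sum_i\frac1{\delta_i}=1,\qquad \sum_i\frac{t_i}{\delta_i}=4,\qquad \sum_i\frac{t_i^2}{\delta_i}=16.\tag{0.2}$$
These fourteen numbers depend on nine moduli, so there are at least two more relations. In degree $d$ the same count gives at least $(d^2-5d+16)/2$ relations. Theorem 3.1 says that for every $d\ge2$ there are exactly three independent index theorems.

To see why, suppose that all $R_i$ equal one function $R(t,\delta)$, and let two fixed points collide. A local model is $f=\mathrm{id}-v$, where
$$v=\bigl(z^2-\tau^2+gzw,\ \ (\lambda+\mu z)w-z^2+\tau^2\bigr).\tag{0.3}$$
At the fixed points $(\pm\tau,0)$ we have
$$t_\pm=\lambda\pm(\mu+2)\tau,\qquad \delta_\pm=\pm2\tau\bigl(\lambda\pm(\mu+g)\tau\bigr).$$
If the other terms of (0.1) stay holomorphic as $\tau\to0$, then so does $R(t_+,\delta_+)+R(t_-,\delta_-)$. This happens for $R=1/\delta$, since
$$\frac1{\delta_+}+\frac1{\delta_-}=\frac{-(\mu+g)}{\lambda^2-(\mu+g)^2\tau^2},$$
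and it fails for $R=1/\delta^2$. The four parameters in (0.3) are enough to force $\delta R$ to be holomorphic. Next let a fixed point become a point of indeterminacy. Then $t$ and $\delta$ grow like $\alpha^{-1}$ and $\alpha^{-2}$ for a small parameter $\alpha$, while $R$ must remain bounded. This leaves only the numerators $1,t,t^2,\delta$.

The main task is to carry an identity between germs all the way to these degenerations. For this we regard (0.1) as an abelian relation of a web. That abelian relations form a local system is a basic principle of web geometry [PP], and its formulation by $\mathcal D$-modules is due to Hénaut [H].

In §1 we determine how the spectra degenerate in codimension one. In §2 we show that the monodromy of a relation is trivial up to constants, and we find its poles. The classifications are deduced in §3 and §4.

## §1. Spectra and their degenerations

We begin with a setting that covers both endomorphisms and foliations. Let $Y$ be a connected complex projective manifold of dimension $n\ge1$, let $L$ be a line bundle, and let
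$$0\to L\to\mathcal A\to T_Y\otimes L\to0\tag{1.1}$$
be an extension of vector bundles. A section $\sigma$ of $\mathcal A$ has an image $v\in H^0(T_Y\otimes L)$. By a *zero* of $\sigma$ we mean a zero of $v$. At a zero $p$ we have
$$\alpha=\sigma(p)\in L_p,\qquad M=Dv(p)\in\mathrm{End}(T_pY)\otimes L_p.$$
We call $j_p=(\alpha,M)$ the *jet* at $p$. If $\alpha\ne0$, we put
$$A_p=-M/\alpha,\qquad \chi(p)=(c_1(A_p),\dots,c_n(A_p)),$$
where $c_k$ is the $k$-th elementary symmetric function of the eigenvalues. Thus $c_n=\det$.

Three parameter spaces $V$ will be treated together.

**(A)** Here $Y=\mathbf P^n$, $L=\mathcal O(d-1)$ with $d\ge2$, and (1.1) is the twisted Euler sequence. The space $V=H^0(\mathcal A)$ consists of tuples $(P_0,\dots,P_n)$ of forms of degree $d$. In the chart $x_0=1$ we have $\alpha=P_0(p)$ and $v=\sum_k(P_k-x_kP_0)\partial_k$. The zeros with $\alpha\ne0$ are the fixed points of $f=[P_0:\dots:P_n]$, and $A_p=I-Df(p)$.

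**(B)** Here $Y$ is arbitrary, and $V=H^0(\mathcal A)$ is assumed to surject onto $\mathcal A/\mathfrak m_p^4\mathcal A$ and onto $\mathcal A/\mathfrak m_p^2\mathfrak m_q^2\mathcal A$ for all $p\ne q$. This holds, for example, for $\mathcal A=L\oplus(T_Y\otimes L)$ when $L$ is a high power of an ample bundle.

**(C)** Here $V$ is the space of polynomial vector fields $v=v_0+\dots+v_d$ on $\mathbf C^n$, with $v_k$ homogeneous of degree $k$ and $n,d\ge2$. There are two kinds of zeros. At a *finite* zero $p$ we fix $\alpha=-1$, so that the jet is just $M=A_p=Dv(p)$. The zeros *at infinity* are the zeros of $v_d$ on $\mathbf P^{n-1}$ in the sense of (A), and for them $\chi$ takes values in $\mathbf C^{n-1}$.

We call $\sigma\in V$ *nondegenerate* if $\alpha\ne0$ and $\det M\ne0$ at all of its zeros.

For each kind of zero, the pairs $(\sigma,p)$ form a vector bundle $\mathcal I$ over $Y$, $\mathbf C^n$ or $\mathbf P^{n-1}$. So $\mathcal I$ is smooth and irreducible, and $\dim\mathcal I=\dim V$. On each fibre $\mathcal I_p$ the jet is a surjective linear map. The Jacobian of the projection $\pi:\mathcal I\to V$ is $\det M$, up to a unit. Its zero set
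$$\Delta=\{\det M=0\}\subset\mathcal I$$
is an irreducible divisor. A general $\sigma$ is nondegenerate.

Let $\mathcal I_2$ be the variety of triples $(\sigma,p,q)$, where $p\ne q$ are zeros of prescribed kinds. The conditions at $p$ and $q$ are linearly independent. Hence $\mathcal I_2$ is also an irreducible vector bundle of dimension $\dim V$. When we say that $\chi$ is dominant on a subvariety, we include that it is defined at the general point of that subvariety.

**Lemma 1.1.**

(i) *The map $(\chi(p),\chi(q))$ is dominant on $\mathcal I_2$.*

(ii) *On every prime divisor of $\mathcal I_2$, at least one of $\chi(p)$, $\chi(q)$ is dominant.*

**Proof.** Fix $p\neq q$. We first determine which pairs of jets occur.

In (B) all pairs occur. The same is true in (C) when the zeros are of different kinds, because the 1-jet at a finite point and the form $v_d$ can be prescribed independently.

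In (A) take $p=e_0$ and $q=e_1$. Then $\alpha_p$ is the coefficient of $x_0^d$ in $P_0$, and $M_p+\alpha_pI$ is the matrix of coefficients of $x_0^{d-1}x_l$ in $P_k$, for $k,l\ne0$. The description at $q$ is symmetric. These coefficients are all different, except when $d=2$ and $n\ge2$. In that case the coefficients of $x_0x_1$ in $P_2,\dots,P_n$ are shared. This also covers two zeros at infinity in (C).

For two finite zeros in (C), take $p=0$ and $q=e_1$. If $d\ge3$ the jets are independent. If $d=2$, the only constraint is $M_qe_1=-M_pe_1$.

So $j_p$ can always be prescribed freely. When the jets are not independent, the matrices have size at least two. The constraint then restricts only the image under $M_q$ of the direction $e$ of the line $pq$. If $e$ is not an eigenvector of $M_p$, it can be met by prescribing $M_qe=b$ with $b$ not proportional to $e$. Companion matrices in a basis beginning with $e,b$ then realize every characteristic polynomial.

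We conclude that, for given $j_p$, the vector $\chi(q)$ takes all values. The only possible exception is that the jets are dependent and $e$ is an eigenvector of $M_p$. This proves (i).

For (ii), let $D$ be a prime divisor on which $\chi(p)$ is not dominant. Then $D$ lies in $\{G(j_p)=0\}$, where $G$ is a nonzero polynomial invariant under conjugation of $M$. Indeed, we can take $G=\alpha$, or else the equation of a hypersurface containing the image of $D$, with denominators cleared.

This equation vanishes on no fibre of the bundle $\mathcal I_2$. Therefore $D$ meets a general fibre in a set containing the full preimage of some irreducible component $C$ of $\{G=0\}$. The hypersurface $C$ is stable under conjugation, because the general linear group is connected. For matrices of size at least two the scalars have codimension at least three. Hence $C$ contains a jet for which $e$ is not an eigenvector. By the preceding paragraph, $\chi(q)$ is dominant on $D$. ⋄

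We next examine a general point of $\Delta$. Suppose that $\pi$ has local degree two there. Since $\mathcal I$ is smooth, there are local coordinates in which $\pi(s,\tau)=(s,\tau^2)$. Let $\iota$ be the involution $\tau\mapsto-\tau$.

Suppose also that $\alpha\ne0$ and that $A$ has distinct eigenvalues $\varepsilon,\lambda_2,\dots,\lambda_n$, with $\varepsilon=0$ on $\Delta$. (For zeros at infinity, read $n-1$ for $n$.) Then $\varepsilon$ is $\tau$ times a unit. Write $\varepsilon'=\iota^*\varepsilon$ and $\lambda_k'=\iota^*\lambda_k$. The functions
$$\beta_k=\frac{\lambda_k'-\lambda_k}{\varepsilon},\qquad \gamma=\frac1\varepsilon+\frac1{\varepsilon'}\tag{1.2}$$
are holomorphic.

**Lemma 1.2.** *At a general point of $\Delta$ these suppositions hold, and the $2n$ functions $\varepsilon,\lambda_k,\beta_k,\gamma$ have independent differentials.*

**Proof.** All the conditions are Zariski open on the irreducible variety $\Delta$, so one example suffices. For $n\ge2$, use coordinates $(z,w_2,\dots,w_n)$, put $\alpha=-1$, and let $v$ have components
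$$z^2-\tau^2+gzw_2,\qquad (l_2+\mu_2z)w_2-z^2+\tau^2,\qquad (l_k+\mu_kz)w_k\quad(k\ge3).\tag{1.3}$$
Here the $l_k$ are distinct and nonzero. For $\tau=0$ the origin is a zero of multiplicity two. At the zero $z=\tau$, $w=0$ the eigenvalues are
$$\varepsilon=2\tau+\frac{2g}{l_2}\tau^2+O(\tau^3),\qquad \lambda_k=l_k+\mu_k\tau+O(\tau^2).$$
So on $\tau=0$ we have $\lambda_k=l_k$, $\beta_k=-\mu_k$ and $\gamma=-g/l_2$. The Jacobian with respect to $(\tau,l,\mu,g)$ is therefore invertible.

For $n=1$, take $v=z^2-\tau^2$ and $\alpha=-(1+gz)$. Then $\gamma=g$, and the conclusion is the same.

These families belong to $V$ in (A) and (C). In (B), choose local coordinates and a local splitting of (1.1), and lift the 3-jets of the model linearly to $V$. The resulting terms of order four move the two zeros and their eigenvalues by $O(\tau^3)$. They do not affect the values of $\lambda_k,\beta_k,\gamma$ at $\tau=0$. ⋄

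Now let $D\subset V$ be a prime divisor with local equation $t=0$, and let $\sigma_0$ be a general point of $D$. Since $\mathcal I$ is irreducible of dimension $\dim V$, the section $\sigma_0$ has finitely many zeros. For each zero $p$, the pair $(\sigma_0,p)$ is a general point of a component of $\pi^{-1}(D)$.

We call $p$ *regular* if $\chi$ is dominant on that component. In that case $\pi$ is a local isomorphism at $(\sigma_0,p)$, and $(\chi,t)$ is a submersion there.

**Proposition 1.3.** *Let a nondegenerate $\sigma$ tend to $\sigma_0$. Then every zero of $\sigma$ tends to a regular zero of $\sigma_0$, with the following possible exceptions. At most one of the three cases occurs.*

(a) *Exactly one zero tends to a non-regular zero, at which $\det M\ne0$.*

(b) *Exactly two zeros collide, at a general point of $\Delta$.*

(c) *We are in (C), and $D$ is the locus where the components of $v_d$ have a common zero. One zero at infinity tends to a zero with $\alpha=0$, and exactly one finite zero escapes to infinity.*

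**Proof.** Two distinct zeros of $\sigma_0$ determine a general point of a prime divisor of $\mathcal I_2$. By Lemma 1.1(ii), at most one zero of $\sigma_0$ is not regular. If $\det M\ne0$ at this zero, it is the limit of exactly one zero of the same kind. Otherwise it is a general point of $\Delta$, and it is the limit of exactly two by Lemma 1.2.

It remains to consider finite zeros in (C) that have no limit in $\mathbf C^n$. They can tend only to a point $q\in\mathbf P^{n-1}$ with $v_d(q)=0$. Such a $q$ is a zero at infinity with $\alpha=0$. It is therefore the unique non-regular zero, and $(\sigma_0,q)$ is a general point of the irreducible divisor $\{\alpha=0\}$. In particular $\det M\ne0$ at $q$.

Take $q=e_1$. The homogenized equations $v=0$ have, at $(0:q)$, the Jacobian matrix with columns
$$v_{d-1}(q),\quad \partial_2v_d(q),\quad\dots,\quad\partial_nv_d(q).\tag{1.4}$$
These columns are arbitrary, so the matrix is invertible for general $\sigma_0$. Thus exactly one finite zero escapes. ⋄

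## §2. Denominators of local indices

By Lemma 1.1(i) and generic smoothness, there is a hypersurface $\Gamma\subset V$ with the following properties. Every $\sigma$ in $U=V\setminus\Gamma$ is nondegenerate. The zeros form an unramified covering $X\to U$, of degree $N$ say, and each kind of zero gives a connected component of $X$. Finally, if we label the zeros locally and write $\chi_i=\chi(p_i)$, then each pair $(\chi_i,\chi_j)$ with $i\ne j$ is a submersion on $U$.

A *relation* is a tuple $(u_1,\dots,u_N)$ of holomorphic germs on $U$ such that $u_i$ is a function of $\chi_i$ and $\sum_iu_i=0$. An index theorem gives a relation, once we absorb its constant into one term and move the base point slightly into $U$.

Since $(\chi_i,\chi_j)$ is a submersion, we have:
$$\text{a relation with at most two nonzero terms has constant terms.}\tag{2.1}$$

**Proposition 2.1.** *The relations form a local system on $U$.*

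**Proof.** Work locally, and let $\mathcal D$ be the sheaf of differential operators. Consider the $\mathcal D$-module $\mathcal M$ with generators $e_1,\dots,e_N$ and defining equations
$$e_1+\dots+e_N=0,\qquad \xi e_i=0\ \text{ for every vector field $\xi$ with } d\chi_i(\xi)=0.$$
Its holomorphic solutions are the relations.

Filter $\mathcal M$ by order. In the associated graded module, the second group of equations forces $e_i$ to be supported on the conormal bundle of the fibres of $\chi_i$. These $N$ subbundles of $T^*U$ meet pairwise only in the zero section. So near a nonzero covector at most one $e_i$ survives, and the first equation kills it.

The characteristic variety of $\mathcal M$ thus lies in the zero section. Such a module is a vector bundle with integrable connection, and its solutions form a local system [HTT, §2.2 and §4.2]. ⋄

**Proposition 2.2.** *Let $(u_i)$ be a relation. Under analytic continuation, the forms $du_i$ define a single-valued holomorphic 1-form $\theta$ on $X$. Near a general point $\sigma_0$ of a component of $\Gamma$, every term attached to a regular zero of $\sigma_0$ extends holomorphically across $\Gamma$.*

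**Proof.** Let $t=0$ be a local equation of $\Gamma$ at $\sigma_0$, and let $p_i$ be a regular zero. We may complete $(\chi_i,t)$ to a coordinate system on a small polydisc $W$ around $\sigma_0$. Any branch of $u_i$ on $W\setminus\Gamma$ is killed by the derivatives in $t$ and in the added coordinates. Hence it is a single-valued function of $\chi_i$ alone, and it extends to $W$.

Continue the relation once around $t=0$ and subtract the original relation. The difference is again a relation. Its terms at regular zeros vanish. By Proposition 1.3 at most two terms remain, and by (2.1) they are constant.

So each such loop acts trivially on the local system of relations modulo constant ones. Since $V$ is a vector space, the conjugates of these loops generate $\pi_1(U)$. The quotient local system therefore has trivial monodromy. ⋄

For the rest of this section $\mathcal I$ denotes the variety of all zeros in (A) and (B), and the variety of finite zeros in (C).

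**Proposition 2.3.** *There is an algebraic subset $E\subset\mathcal I$ of codimension at least two with the following property. Near each point of $\mathcal I\setminus E$, the form $\theta$ has a primitive $u$ such that $u\cdot\det M$ is holomorphic.*

**Proof.** It suffices to examine a general point $(\sigma_0,p)$ of each prime divisor of $\mathcal I$ that lies over $\Gamma$.

Suppose first that the divisor is not $\Delta$. If $p$ is regular, Proposition 2.2 applies. Otherwise we are in case (a) of Proposition 1.3. The term at $p$ is then minus the sum of the other terms, all of which extend holomorphically.

Now take a general point of $\Delta$, so that we are in case (b). The sum of the two colliding terms is minus the sum of the regular ones, so it extends holomorphically. In the notation of Lemma 1.2 this means that
$$\theta+\iota^*\theta=dh\tag{2.2}$$
for a function $h$ that is holomorphic across $\Delta$.

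By Lemma 1.2 we may complete $\varepsilon,\lambda_k,\beta_k,\gamma$ to a coordinate system on a polydisc in $\mathcal I$. The eigenvalues $(\varepsilon,\lambda)$ serve as local coordinates on the target of $\chi$. Hence $\theta=dR(\varepsilon,\lambda)$, where $R$ is defined for $\varepsilon\ne0$ and has single-valued differential. We can write
$$R=\kappa\log\varepsilon+\sum_{k\in\mathbf Z}r_k(\lambda)\,\varepsilon^k,$$
with $\kappa$ constant. By (1.2),
$$\varepsilon'=(\gamma-1/\varepsilon)^{-1},\qquad \lambda_k'=\lambda_k+\varepsilon\beta_k.$$
Evaluate (2.2) on the coordinate field $\partial/\partial\gamma$. The form $\theta$ contributes nothing, and we obtain
$$-\,\iota^*\Bigl(\varepsilon^2\,\frac{\partial R}{\partial\varepsilon}\Bigr)=\frac{\partial h}{\partial\gamma}.$$
So $\varepsilon^2\,\partial R/\partial\varepsilon$ is holomorphic, and $r_k=0$ for $k\le-2$.

Finally, integrate (2.2) over a small loop around $\Delta$. This gives $4\pi i\kappa=0$. Thus $\varepsilon R$ is holomorphic, and $\det M$ is $\varepsilon$ times a unit. ⋄

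We can now prove the theorem on denominators.

**Theorem 2.4.** *For every relation there is an entire function $B$ on $\mathbf C^n$ such that*
$$u_i=\frac{B(\chi_i)}{c_n(\chi_i)}+\text{constant}\tag{2.3}$$
*for all zeros $p_i$ in (A) and (B), and for all finite zeros in (C). In (A) and (B), the function $B$ is a polynomial of degree at most $n$, where $\deg c_k=k$.*

**Proof.** Choose a general point $p$ of $Y$, or of $\mathbf C^n$. Then the vector space $\mathcal I_p$ meets $X$, and it meets $E$ in codimension at least two. In particular $\mathcal I_p\setminus E$ is simply connected.

The local primitives of Proposition 2.3 therefore glue to a meromorphic function $u$ on $\mathcal I_p\setminus E$. By Hartogs' theorem, $F=u\cdot\det M$ extends to an entire function on $\mathcal I_p$.

On some open subset of $\mathcal I_p$, the function $u$ is a function of $\chi$. By the identity theorem, $F$ depends only on the jet, and it is invariant under conjugation of $M$.

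In (C) it follows, by evaluating $F$ on companion matrices, that $F=B(\chi)$ with $B$ entire.

In (A) and (B), the map $\chi$ is unchanged when $\sigma$ is multiplied by a scalar. So $F(\alpha,M)$ is homogeneous of degree $n$. Being entire, it is a polynomial. Consequently
$$u=\frac{F(-1,A)}{\det A},$$
and the numerator is an invariant polynomial in $A$ of degree at most $n$.

In all cases $\chi$ is a submersion at a general point of $\mathcal I_p$. Near such a point of $\mathcal I$, the form $\theta$ is the pullback under $\chi$ of a form on $\mathbf C^n$, which must then be $d(B/c_n)$. Since $X\cap\mathcal I$ is connected, $\theta=\chi^*d(B/c_n)$ on all of it. This gives (2.3). ⋄

## §3. Endomorphisms and foliations

We identify invariant polynomials on $n\times n$ matrices with polynomials in $c_1,\dots,c_n$. Let $\mathrm p(k)$ be the number of partitions of $k$, with $\mathrm p(0)=1$.

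**Theorem 3.1.** *Assume (A) or (B). Let $\sigma_0$ be nondegenerate, with zeros $p_1,\dots,p_N$, and let $R_i$ be a holomorphic germ at $\chi(p_i)$. Then $\sum_iR_i(\chi(p_i))$ is constant near $\sigma_0$ if and only if*
$$R_i=\frac{B}{c_n}+\text{constant}\qquad(i=1,\dots,N)$$
*for a single invariant polynomial $B$ of degree at most $n$.*

*In particular, let $n\ge1$ and $d\ge2$. Up to constant terms, every index theorem for endomorphisms of $\mathbf P^n$ of degree $d$ has the form*
$$\sum_{f(p)=p}\frac{B(I-Df(p))}{\det(I-Df(p))}=\text{constant},\qquad \deg B\le n.\tag{3.1}$$
*These span a space of dimension $\mathrm p(0)+\dots+\mathrm p(n)-1$.*

**Proof.** Suppose that the sum is constant. Theorem 2.4 gives the stated form of $R_i$ on an open subset of its domain, and hence as a germ.

Conversely, let $B$ be given. Each term $B(A_p)/\det A_p$ equals $F(\alpha,M)/\det M$, for a polynomial $F$ that is homogeneous of degree $n$. The sum is a rational function on $V$. Its only possible polar divisor is the closure of $\pi(\Delta)$.

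At a general point of that divisor, the two colliding terms have the form $H(s,\tau)/\tau$ and $-H(s,-\tau)/\tau$, with $H$ holomorphic. Their sum is holomorphic. So the whole sum is a polynomial on $V$. It is homogeneous of degree zero, and therefore constant.

For the dimension count, note that $B/c_n$ is constant exactly when $B$ is a multiple of $c_n$. ⋄

The identities (3.1) themselves are due to Guillot [G]. For the values of the constants, see [A] and [R, Application 1].

A section $v$ of $T_Y\otimes L$ defines a foliation by curves. At a singular point its linear part is defined only up to a scalar. A local index must therefore be invariant under $c_k\mapsto a^kc_k$.

**Corollary 3.2.** *Let $n\ge2$. Consider foliations of $\mathbf P^n$ of degree $d\ge2$. Alternatively, consider foliations given by sections of $T_Y\otimes L$, where $Y$ is any projective manifold of dimension $n$ and $L$ is a sufficiently high power of an ample bundle. In both cases, up to constant terms, every index theorem is a Baum–Bott formula* [BB],
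$$\sum_{v(p)=0}\frac{B(Dv(p))}{\det Dv(p)}=\text{constant},\qquad B\text{ homogeneous of degree }n.$$

**Proof.** Use (A) in the first case, and (B) with $\mathcal A=L\oplus(T_Y\otimes L)$ in the second. In both cases $V\to H^0(T_Y\otimes L)$ is surjective. A section with simple zeros has a nondegenerate lift, because we may add a general section of $L$.

An index theorem for foliations thus gives one on $V$. By Theorem 3.1 its local terms are $B/c_n$ plus constants, with $\deg B\le n$. Invariance under scaling forces $B$ to be homogeneous of degree $n$. ⋄

**Remark 3.3.** There are no multiplicative index theorems either. Suppose that $\prod_iR_i(\chi(p_i))$ is a nonzero constant and that the $R_i$ are algebraic functions. Taking logarithms and applying Theorem 3.1, we find that $R_i$ is a constant multiple of $\exp(B/c_n)$. This is algebraic only if it is constant.

## §4. Polynomial vector fields

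We turn to (C). A nondegenerate $v$ defines a foliation of $\mathbf P^n$ of degree $d$ that leaves the hyperplane at infinity invariant. In the coordinates $z=1/x_1$ and $w_k=x_k/x_1$, it is generated by $z^{d-1}v$.

At a zero $q$ at infinity, the linear part of this generator has normal eigenvalue $-\alpha$ and tangential part $-\alpha A_q$. Up to a scalar, its spectrum is therefore that of $1\oplus A_q$. For $n=2$, the number $1/A_q$ is the Camacho–Sad index of the line at infinity.

Let $p$ run over the finite zeros and $q$ over the zeros at infinity. Three families of index theorems are known. In each of them the numerator is an invariant polynomial:
$$\sum_p\frac{B(A_p)}{\det A_p}=0,\qquad \deg B<n;\tag{4.1}$$
$$\sum_q\frac{B'(A_q)}{\det A_q}=\text{constant},\qquad \deg B'\le n-1;\tag{4.2}$$
$$\sum_p\frac{B(A_p)}{\det A_p}+\sum_q\frac{B(1\oplus A_q)}{\det A_q}=\text{constant},\qquad B\text{ homogeneous of degree }n.\tag{4.3}$$

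The Euler–Jacobi theorem [GH, Ch. 5] states that $\sum_pG(p)/\det Dv(p)=0$ for every polynomial $G$ of degree less than $n(d-1)$. This gives (4.1). Formula (4.2) is (3.1) for the endomorphism of $\mathbf P^{n-1}$ defined by $v_d$. For $n=2$ it is the Camacho–Sad formula [CS]. Formula (4.3) is the Baum–Bott theorem.

**Theorem 4.1.** *Let $n\ge2$ and $d\ge2$. Up to constant terms, every index theorem for polynomial vector fields of degree $d$ on $\mathbf C^n$, involving both the finite zeros and the zeros at infinity, is a sum of identities (4.1), (4.2) and (4.3).*

**Proof.** By Theorem 2.4, the finite terms are $B/c_n$ plus constants, where $B$ is entire. Expand $B=\sum_{k\ge0}B_k$ into homogeneous invariant polynomials, and put
$$T_k(v)=\sum_p\frac{B_k(A_p)}{\det A_p}.$$
Replace $v$ by $av$, with $a$ near $1$. The terms at infinity do not change, so $\sum_ka^{k-n}T_k(v)$ is independent of $a$. Hence the rational function $T_k$ vanishes identically for every $k\ne n$.

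We claim that $B_k=0$ for $k>n$. Suppose not, and write $B_k=c_n^{\,j}C$, where $c_n$ does not divide $C$. Then $nj\le k$.

Let $v$ tend to a general point of the divisor in Proposition 1.3(c), with $v_d(e_1)=0$ in the limit. Exactly one finite zero $p=z^{-1}(1,w)$ escapes, and $z\to0$. The other finite zeros tend to regular zeros, so their contributions to $T_k$ stay bounded.

At the escaping zero we have $A_p=z^{1-d}K$. Here $K$ is the matrix of partial derivatives, with respect to $x_1,\dots,x_n$, of the homogenized components of $v$ at $(z,1,w)$. By Euler's identity, $K(1,w)^{\mathsf T}$ is $-z$ times the vector of their derivatives in the homogenizing variable. Since the matrix (1.4) is invertible, $\det K/z$ has a finite nonzero limit.

The limit of $K$ is $Dv_d(e_1)$, which is a general matrix annihilating $e_1$. Its characteristic polynomial is therefore general in $\{c_n=0\}$, and $C(K)$ has a nonzero limit. It follows that the contribution of $p$ to $T_k$ has exact order
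$$j-1-(d-1)(k-n)$$
in $z$.

Since $T_k=0$, this order is nonnegative. So
$$j-1\;\ge\;(d-1)(k-n)\;\ge\;k-n\;\ge\;1.$$
On the other hand, $k-n\ge n(j-1)\ge2(j-1)$. These inequalities are incompatible, which proves the claim.

Now subtract (4.1) for $B_0+\dots+B_{n-1}$, and (4.3) for $B_n$. What remains is an index theorem involving only the zeros at infinity. The form $v_d$ ranges over an open set, so this is an index theorem for endomorphisms of $\mathbf P^{n-1}$. By Theorem 3.1 it has the form (4.2). ⋄

**Example 4.2.** For $n=2$ and any $d\ge2$ there are exactly four independent index theorems. They are the Euler–Jacobi relations with numerators $1$ and $\operatorname{tr}Dv$, the Camacho–Sad formula, and the Baum–Bott formula.

**Remark 4.3.** The hypothesis $n\ge2$ cannot be dropped from Theorem 4.1. A quadratic vector field on $\mathbf C$ has eigenvalues $\lambda$ and $-\lambda$ at its two zeros, so every odd function gives an index theorem.
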